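\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SG}{\mathfrak S}
\newcommand{\calF}{\mathcal F}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Des}{\mathrm{Des}}
\newcommand{\cx}{\mathrm{cx}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tw}[2]{{}^{\sigma_{#1}}\!#2}

\title[Cohomology of Hecke algebras]{Finite generation of the cohomology of Hecke algebras and the complexity of $0$-Hecke algebra modules}
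\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hecke algebra, $0$-Hecke algebra, specialization functor, Hochschild cohomology, support variety, complexity}
\subjclass[2020]{20C08, 16E40, 05E10}

\begin{document}

\begin{abstract}
Let $H$ be the Hecke algebra of a finite Coxeter group over a commutative Noetherian ring, with arbitrary and not necessarily invertible parameters.
We prove that the Evens--Venkov theorem holds for $H$: its Hochschild cohomology is a finitely generated algebra, over which the cohomology with coefficients in any finitely generated bimodule is a finitely generated module.
The proof rests on explicit cohomology classes that exist for every Coxeter group of finite rank and commute with specialization.
They give a single theory of support varieties for generic Hecke algebras, Hecke algebras at roots of unity in every characteristic, and $0$-Hecke algebras.
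We then show that the largest complexity of a module of the $0$-Hecke algebra of $\SG_n$ is $n-2$, and bound the complexity of a module from below in terms of its character.
Finally, we show that a $0$-Hecke module has a symmetric quasisymmetric characteristic exactly when it lifts stably to the generic Hecke algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Iwahori--Hecke algebras form families of algebras whose members have very different representation theories.
Let $(W,S)$ be a Coxeter system and $R$ a commutative ring.
The Hecke algebra $H$ is generated over $R$ by elements $T_s$ $(s\in S)$, subject to the braid relations and to quadratic relations $T_s^2=a_sT_s+b_s$.
For $W=\SG_n$ and $(a_s,b_s)=(q-1,q)$, we denote it by $H_{R;q}(\SG_n)$.
Over a field, this algebra is semisimple for generic $q$, cellular for $q\neq0$, and the $0$-Hecke algebra for $q=0$.

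Kim, Lee, and Oh \cite{26KLO} pointed out that the framework shared by the nonzero parameters does not apply at $q=0$, and asked how the theories can be connected nonetheless.
They studied the specialization functors $\calF_{\theta_q}$, which evaluate an $H_{\C[v^{1/2}];v}(\SG_n)$-module at $v^{1/2}=q$.
They obtained the $0$-Hecke skew Specht modules $X_{\lambda/\mu}$ and the dual plactic class modules $\mathscr D_Q$ by applying $\calF_{\theta_0}$ to modules that are free over $\C[v^{1/2}]$, and showed that every module obtained in this way has a symmetric quasisymmetric characteristic.

For finite groups, non-semisimple representation theory is organized by support varieties.
These rest on the theorem of Evens \cite{61Evens} and Venkov \cite{59Venkov} that group cohomology is finitely generated.
By \cite{04SS,04EHSST}, the theory extends to a finite-dimensional self-injective algebra $\Lambda$ provided that the following condition holds.
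\begin{itemize}
\item[\textbf{Fg}.] The Hochschild cohomology $\HH^*(\Lambda)$ is a finitely generated algebra, and $\Ext^*_\Lambda(M,N)$ is a finitely generated $\HH^*(\Lambda)$-module for all finite-dimensional modules $M$ and $N$.
\end{itemize}
This condition already fails for some Frobenius algebras of dimension four \cite{05BGMS}.
The proofs for groups do not carry over to Hecke algebras, which have no natural coproduct.

Let us recall what is known.
In characteristic zero, Benson, Erdmann, and Mikaelian \cite{10BEM} computed the cohomology of the trivial module at a root of unity in type $A$, and at a root of unity of odd order in types $B$ and $D$.
Linckelmann \cite{11Lin} proved \textbf{Fg} in these cases, using a separable equivalence with a tensor product of algebras of finite representation type.
For applications, see \cite{11BE,19NX}, and for tame Hecke algebras, see \cite{11SS}.
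Benson \cite{24Ben} computed the Ext algebra of the nilCoxeter algebra of $\SG_n$.
For $0$-Hecke algebras, the groups $\Ext^1$ between irreducible modules and the representation type were determined in \cite{02DHT,05Fayers,11DY}.
As far as we know, \textbf{Fg} has remained open in general for $0$-Hecke algebras, in positive characteristic (even in type $A$), for exceptional types, and for unequal parameters.

The purpose of this paper is to prove \textbf{Fg} in all these cases, by a construction that is compatible with specialization, and to apply it to $0$-Hecke algebras.

In Section~\ref{sec: classes}, we construct classes
\[
p_j\in\HH^{2j}(H)\qquad(1\le j\le r)
\]
for every Coxeter group of finite rank, where $r$ is the largest rank of a finite standard parabolic subgroup (Definition~\ref{def: classes}).
They are given by explicit cocycles on the tensor square of a bimodule resolution of $H$, and no parameter is inverted.
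The resolution is a two-sided deformation of the chain complex of the Davis complex \cite{08Davis}.
It is related to the deformed Coxeter complexes of \cite{93Kato,94Mathas,05LS} and to the resolutions of \cite{14OS}.
Products of copies of the reflection representation were used to study the cohomology of $W$ in \cite{00DS}.
The main new ingredient here is the cocycle of Proposition~\ref{prop: cocycle}.

In Section~\ref{sec: finite generation}, we prove the main theorem: if $R$ is Noetherian and $B$ is an $H$-bimodule that is finitely generated over $R$, then
\[
\HH^*(H,B)\ \text{ is a finitely generated $R[p_1,\ldots,p_r]$-module}
\]
(Theorem~\ref{thm: main}).
In particular, every Hecke algebra of a finite Coxeter group over a field satisfies \textbf{Fg}.
The Hochschild cohomology of an affine Hecke algebra is also finitely generated, including at $q=0$ (Corollary~\ref{cor: Fg}).
The resulting support varieties are compatible with the functors $\calF_{\theta_q}$ (Corollary~\ref{cor: specialization}).

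In Section~\ref{sec: complexity}, we turn to the $0$-Hecke algebra of $\SG_n$ with $n\ge3$.
For a module $M$, let $d_i(M)$ be the rank of $T_i$ on $M$, and set
\[
\Delta(M):=\sum_{i=1}^{n-1}(-1)^{i-1}\binom{n-2}{i-1}d_i(M).
\]
We prove that
\[
\lim_{z\to-1}\,(1+z)^{n-2}\sum_{i\ge0}\dim\Ext^i(M,N)\,z^i=\frac{\Delta(M)\Delta(N)}{2^{n-3}(n-1)!}
\]
and that the largest complexity of a module is $n-2$ (Theorem~\ref{thm: complexity}).
It follows that if $M$ has complexity $d$, then $i\mapsto d_i(M)$ is a polynomial of degree at most $d$.
We also show that $X_{\lambda/\mu}$ and $\mathscr D_Q$ have complexity at most $n-3$.

In Section~\ref{sec: lifting}, we consider the question, left open in \cite[Remark 3.6]{26KLO}, of which $0$-Hecke modules are specializations of modules that are free over the ground ring.
We do not classify them, but we answer the question up to adding such modules as direct summands.
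Over $\C[v^{1/m}]$ with $m\ge3$, the symmetry of the quasisymmetric characteristic is then the only condition (Theorem~\ref{thm: lifting}).

\section{Preliminaries}\label{sec: prelim}

Throughout this paper, $R$ is a commutative ring, and unadorned tensor products are taken over $R$.
The ring $R$ acts centrally on all bimodules.
We write $[a,b]$ for $\{i\in\Z\mid a\le i\le b\}$.

\subsection{Coxeter groups}
Let $(W,S)$ be a Coxeter system with $S$ finite, and fix a total order on $S$.
For $I\subseteq S$, let $W_I$ be the subgroup generated by $I$, and let $W^I$ be the set of shortest representatives of $W/W_I$.
We denote by $\Pi_I\subseteq\Phi_I^+\subseteq\Phi_I$ the simple roots, positive roots, and roots of $W_I$ in the geometric representation of $W$.

We call $I$ \emph{spherical} if $W_I$ is finite, and then denote the longest element of $W_I$ by $w_I$.
Let $r$ be the largest size of a spherical subset.
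For $x\in W$, the right descent set $D=\Des_R(x)$ is spherical, and $xw_D\in W^D$.
For $t\in K\subseteq S$, set
\[
[K:t]:=(-1)^{|\{s\in K\,\mid\, s<t\}|}.
\]

For spherical $I$ and $J$, let
\[
N(I,J):=\{d\in W\mid d(\Pi_J)=\Pi_I\}.
\]
An element $d\in N(I,J)$ induces a bijection $J\to I$, $s\mapsto dsd^{-1}$, between totally ordered sets.
We denote its sign by $\varepsilon_J(d)$.
If $u\in N(J,L)$, then $du\in N(I,L)$ and $\varepsilon_L(du)=\varepsilon_J(d)\varepsilon_L(u)$.
We need the following standard facts.

\begin{lemma}\label{lem: Coxeter}
Let $I,J,K,L$ be spherical.
\begin{enumerate}
\item If $wW_Jw^{-1}=W_I$, then $W_IwW_J=W_Iw=wW_J$. This set contains exactly one element of $N(I,J)$, namely its shortest element.
\item If $u$ is the shortest element of $W_KuW_L$ and $uW_Lu^{-1}\subseteq W_K$, then $u(\Pi_L)\subseteq\Pi_K$.
\item Let $t\in K$, $t^*:=w_Ktw_K$, and $J=K\setminus\{t\}$. There are exactly two elements $d\in W_K$ with $d(\Pi_J)\subseteq\Pi_K$, namely $1$ and $\nu:=w_Kw_J\in N(K\setminus\{t^*\},J)$. Moreover,
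\begin{equation}\label{eq: sign}
[K:t]\,(-1)^{\ell(\nu)}+[K:t^*]\,\varepsilon_J(\nu)=0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The shortest element of $wW_J$ maps $\Phi_J$ onto $\Phi_I$ and sends $\Pi_J$ to positive roots.
Hence it maps $\Phi_J^+$ onto $\Phi_I^+$, and $\Pi_J$ onto $\Pi_I$.
Conversely, $N(I,J)\subseteq W^J$.

(2) By Kilmoyer's theorem \cite[Lemma 2.25]{08AB}, $W_K\cap uW_Lu^{-1}$ is generated by $K\cap uLu^{-1}$.
No proper subset of $L$ generates $W_L$, so $uLu^{-1}\subseteq K$.
Since $u\in W^L$, the assertion follows.

(3) Suppose that $d(\Pi_J)=\Pi_{K\setminus\{t'\}}$.
There is a constant $c\neq0$ such that, for all $\beta\in\Phi_K$, the $\alpha_{t'}$-coordinate of $d(\beta)$ is $c$ times the $\alpha_t$-coordinate of $\beta$.
Thus the inversion set of $d$ is empty if $c>0$, and is $\Phi_K^+\setminus\Phi_J^+$ if $c<0$.
These are the inversion sets of $1$ and $\nu$.

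The element $\nu$ maps $\Pi_J$ onto $\Pi_{K\setminus\{t^*\}}$, and it sends $\alpha_t$ to $-\alpha_{t^*}$ modulo the span of $\Pi_{K\setminus\{t^*\}}$.
Its determinant on the span of $\Pi_K$ is therefore $-[K:t][K:t^*]\,\varepsilon_J(\nu)$.
This determinant also equals $(-1)^{\ell(\nu)}$, which gives \eqref{eq: sign}.
\end{proof}

\subsection{Hecke algebras}
Choose $a_s,b_s\in R$ for $s\in S$ such that $(a_s,b_s)=(a_t,b_t)$ whenever $s$ and $t$ are conjugate in $W$.
The \emph{Hecke algebra} $H$ is the $R$-algebra with basis $\{T_w\mid w\in W\}$ and multiplication determined by
\[
T_xT_y=T_{xy}\quad\text{if }\ell(xy)=\ell(x)+\ell(y),\qquad T_s^2=a_sT_s+b_s\quad\text{for }s\in S
\]
(see \cite[Section 7.1]{90Hum}).
The choices $(a_s,b_s)=(0,1)$, $(-1,0)$, and $(0,0)$ give the group algebra, the $0$-Hecke algebra, and the nilCoxeter algebra, respectively.

For $I\subseteq S$, let $H_I$ be the span of $\{T_w\mid w\in W_I\}$.
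Then $H$ is free over $H_I$ on either side.
If $u$ is the shortest element of $W_IuW_J$, then $H_IT_uH_J$ is the span of the $T_w$ with $w$ in this double coset.

If $W$ is finite and $R$ is a field, then $H$ is a Frobenius algebra, and hence self-injective.
Indeed, when $\ell(x)+\ell(y)\le\ell(w_S)$, the coefficient of $T_{w_S}$ in $T_xT_y$ is $1$ if $xy=w_S$ and $0$ otherwise.
So this coefficient defines a nondegenerate associative form.

\subsection{Hochschild cohomology}\label{subsec: HH}
For an $H$-bimodule $B$, let $\HH^*(H,B):=\Ext^*_{H\otimes H^{\op}}(H,B)$.
The algebra $\HH^*(H):=\HH^*(H,H)$ is graded commutative.
If $M$ and $N$ are $H$-modules and $M$ is projective over $R$, then
\begin{equation}\label{eq: Ext and HH}
\Ext^*_H(M,N)\cong\HH^*(H,\Hom_R(M,N))\quad\text{as $\HH^*(H)$-modules.}
\end{equation}

A class $p\in\HH^{2j}(H)$ is a morphism $H\to H[2j]$ in the derived category of bimodules.
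For a complex $C$ of $(H_I,H)$-bimodules, it induces a morphism $C\otimes_H^{\mathbf L}p:C\to C[2j]$, which is natural in $C$.
Hence $p$ acts on $\Ext^*_{H_I\otimes H^{\op}}(C,B)$, and it makes no difference whether it acts through $C$ or through $B$.
This action commutes with the maps in long exact sequences.
Since it is defined through the right $H$-action, it also commutes with restricting the left action, with twisting the left action by an automorphism, and with Frobenius reciprocity for the left action.

\subsection{Complexity}\label{subsec: complexity}
Let $R=k$ be a field and let $W$ be finite.
In this setting, all modules are assumed to be finite-dimensional.
For a graded vector space $E=\bigoplus_{i\ge0}E^i$, set $P_E(z):=\sum_i\dim E^i\,z^i$.
Let $\gamma(E)$ be the least integer $d\ge0$ such that $(1-z)^dP_E(z)$ is bounded for $0\le z<1$.
If $E$ is a finitely generated graded module over a polynomial ring with generators of positive degree, then $P_E$ is rational and $\gamma(E)$ is the Krull dimension of $E$.

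The \emph{complexity} $\cx(M)$ of an $H$-module $M$ is the value of $\gamma$ on its minimal projective resolution.
Equivalently, it is the maximum of $\gamma(\Ext_H^*(M,N))$ over all modules $N$.
We write $\cx_I(M)$ for the complexity of $M$ over $H_I$.
Restricting a resolution shows that $\cx_I(M)\le\cx(M)$.
The complexity of a module is at most the largest complexity of a successive quotient in any filtration.
It is subadditive under outer tensor products, and it is unchanged by twisting by an automorphism.

\section{Cohomology classes of Hecke algebras}\label{sec: classes}

In this section, $W$, $R$, and the parameters are arbitrary.

\subsection{A bimodule resolution}
We regard $H\otimes H$ as a bimodule by $g(h\otimes h')g'=gh\otimes h'g'$.
For spherical $I$, define
\[
\omega_I:=\sum_{x\in W_I}(-1)^{\ell(x)}\,T_x\otimes T_{x^{-1}w_I}
\qquad\text{and}\qquad
Y_I:=H\omega_IH\subseteq H\otimes H.
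\]

\begin{lemma}\label{lem: omega}
Let $I$ be spherical.
\begin{enumerate}
\item There is an involutive algebra automorphism $\sigma_I$ of $H_I$ with $\sigma_I(T_s)=a_s-T_{w_Isw_I}$ for $s\in I$. It satisfies $h\,\omega_I=\omega_I\,\sigma_I(h)$ for all $h\in H_I$.
\item For $J\subseteq I$, we have
\begin{equation}\label{eq: omega expansion}
\omega_I=\sum_{x\in W_I\cap W^J}(-1)^{\ell(x)}\,T_x\,\omega_J\,T_{x'},\qquad\text{where } x':=w_Jx^{-1}w_I.
\end{equation}
Here $x'$ ranges over the shortest representatives of $W_J\backslash W_I$. In particular, $Y_I\subseteq Y_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $s\in I$ and $s^*:=w_Isw_I$.
Pairing the terms indexed by $x$ and $sx$ gives
\[
\omega_I=\rho\,T_{s^*}-T_s\,\rho,\qquad\text{where }\rho:=\sum_{\substack{x\in W_I\\ \ell(sx)>\ell(x)}}(-1)^{\ell(x)}\,T_x\otimes T_{x^{-1}sw_I}.
\]
Since $T_s$ and $T_{s^*}$ satisfy the same quadratic relation,
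\[
T_s\,\omega_I=T_s\rho\,T_{s^*}-a_sT_s\rho-b_s\rho=\omega_I\,(a_s-T_{s^*}).
\]
The map $h\mapsto\omega_Ih$ is injective, because the term of $\omega_Ih$ with first factor $T_{w_I}$ is $\pm T_{w_I}\otimes h$.
Hence the equation $h\,\omega_I=\omega_I\,\sigma_I(h)$ defines an algebra endomorphism $\sigma_I$ of $H_I$.
Its square fixes every $T_s$.

(2) Write each element of $W_I$ as $xy$ with $x\in W_I\cap W^J$ and $y\in W_J$.
Since $x^{-1}w_I$ is the longest element of $W_Jx^{-1}w_I$, the element $x'$ is the shortest one.
Therefore $T_{xy}\otimes T_{(xy)^{-1}w_I}=T_x\,(T_y\otimes T_{y^{-1}w_J})\,T_{x'}$.
Summing with signs gives \eqref{eq: omega expansion}.
\end{proof}

For a left $H_I$-module or a bimodule $B$, let $\tw{I}{B}$ denote $B$ with the left action twisted by $\sigma_I$.
Define a chain complex $Y$ of bimodules by
\[
Y_j:=\bigoplus_{I\text{ spherical},\ |I|=j}Y_I\qquad(0\le j\le r),
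\]
where the component $Y_K\to Y_{K\setminus\{t\}}$ of the differential $\partial$ is $[K:t]$ times the inclusion.
The multiplication map $Y_0=H\otimes H\to H$ kills each $\omega_{\{s\}}=1\otimes T_s-T_s\otimes1$.
So it defines a chain map $Y\to H$.

\begin{proposition}\label{prop: resolution}
\begin{enumerate}
\item The map $H\otimes_{H_I}\tw{I}{H}\to Y_I$, $g\otimes h\mapsto g\,\omega_I\,h$, is a bimodule isomorphism. In particular, $Y_I$ is free as a right $H$-module.
\item The map $Y\to H$ is a homotopy equivalence of complexes of right $H$-modules.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The map is well defined and surjective by Lemma~\ref{lem: omega}(1).
Consider an element $y=\sum_{x\in W^I}T_x\,\omega_I\,h_x$.
The summand indexed by $x$ involves only first factors $T_w$ with $w\in xW_I$, and its term with first factor $T_{xw_I}$ is $\pm T_{xw_I}\otimes h_x$.
Thus $y=0$ only if all $h_x$ vanish.

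(2) For $x\in W$ with $D=\Des_R(x)$, set $\xi_x:=T_{xw_D}\,\omega_D$.
This element equals $\pm T_x\otimes1$ plus terms with shorter first factors.
Hence $\{\xi_x\mid x\in W\}$ is a basis of $H\otimes H$ as a right $H$-module.
We claim that
\[
Y_I=\bigoplus_{\Des_R(x)\supseteq I}\xi_xH.
\]
The inclusion $\supseteq$ follows from Lemma~\ref{lem: omega}(2).
Conversely, let $0\neq y\in Y_I$.
By the proof of (1), every first factor $T_x$ of maximal length in $y$ satisfies $\Des_R(x)\supseteq I$.
Subtracting right multiples of the corresponding $\xi_x$ lowers this length, and the claim follows by induction.

Consequently, $Y$ is the direct sum over $x\in W$ of complexes having one copy of $\xi_xH$ for each subset of $\Des_R(x)$.
For $x\neq1$, this is the augmented chain complex of a nonempty simplex with coefficients in $\xi_xH$, so it is contractible.
For $x=1$, it is $1\otimes H$ in degree $0$, which maps isomorphically onto $H$.
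\end{proof}

It follows that $Y\otimes_HY\to H$ is a quasi-isomorphism of complexes of bimodules.

\subsection{The cocycles}
Let $I$ and $J$ be spherical with $|I|=|J|$.
By Lemma~\ref{lem: Coxeter}(1), the $(H_I,H_J)$-bimodule $H$ is the direct sum of the subbimodules $H_IT_d=T_dH_J$ for $d\in N(I,J)$ and the span of the $T_w$ with $wW_Jw^{-1}\neq W_I$.
Define an $R$-linear map $f_{I,J}:H\to H$ by
\begin{align*}
f_{I,J}(hT_d)&:=\varepsilon_J(d)\,\sigma_I(h)\,T_d&&\text{for $h\in H_I$ and $d\in N(I,J)$,}\\
f_{I,J}(T_w)&:=0&&\text{if $wW_Jw^{-1}\neq W_I$.}
\end{align*}
For $d\in N(I,J)$ and $s\in J$, we have $T_dT_s=T_{dsd^{-1}}T_d$.
The isomorphism $H_J\to H_I$, $T_s\mapsto T_{dsd^{-1}}$, intertwines $\sigma_J$ and $\sigma_I$.
Therefore
\[
f_{I,J}(hgh')=\sigma_I(h)\,f_{I,J}(g)\,\sigma_J(h')\qquad(h\in H_I,\ g\in H,\ h'\in H_J).
\]
By Proposition~\ref{prop: resolution}(1), this is exactly the condition for
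\[
Y_I\otimes_HY_J\to H,\qquad \omega_I\,g\otimes\omega_J\mapsto f_{I,J}(g),
\]
to define a bimodule homomorphism.
For $1\le j\le r$, let
\[
c_j:(Y\otimes_HY)_{2j}\to H
\]
be given by these maps on $Y_j\otimes_HY_j$, and by zero on $Y_i\otimes_HY_{2j-i}$ for $i\neq j$.

\begin{proposition}\label{prop: cocycle}
The map $c_j$ vanishes on boundaries.
\end{proposition}

\begin{proof}
Let $K$ and $L$ be spherical with $|K|=j+1$ and $|L|=j$.
We have to show that $c_j\circ(\partial\otimes1)$ vanishes on $Y_K\otimes_HY_L$ and that $c_j\circ(1\otimes\partial)$ vanishes on $Y_L\otimes_HY_K$.
\smallskip

\textbf{Case 1:} $Y_K\otimes_HY_L$.

By Lemma~\ref{lem: omega}(1), this bimodule is generated by the elements $\omega_KT_u\otimes\omega_L$, where $u$ is shortest in $W_KuW_L$.
By \eqref{eq: omega expansion}, the image of such a generator is
\begin{equation}\label{eq: left boundary}
\sum_{I=K\setminus\{s\}}[K:s]\sum_{x\in W_K\cap W^I}(-1)^{\ell(x)}\,T_x\,f_{I,L}(T_{x'u}),\qquad x'=w_Ix^{-1}w_K.
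\end{equation}
The element $x'u$ is shortest in $W_Ix'u$.
So, by Lemma~\ref{lem: Coxeter}(1), a term vanishes unless $x'u\in N(I,L)$.

Suppose that this condition holds for some term.
Then $uW_Lu^{-1}\subseteq W_K$, and Lemma~\ref{lem: Coxeter}(2) gives $u\in N(J,L)$ for some $J=K\setminus\{t\}$.
The condition now reads $x'\in N(I,J)$.
By Lemma~\ref{lem: Coxeter}(3), it holds for exactly two terms:
\[
(I,x,x')=(J,\nu,1)\quad\text{and}\quad(I,x,x')=(K\setminus\{t^*\},1,\nu),
\]
where $\nu=w_Kw_J$.
Since $T_\nu T_u=T_{\nu u}$, the sum \eqref{eq: left boundary} equals
\[
\varepsilon_L(u)\Big([K:t](-1)^{\ell(\nu)}+[K:t^*]\,\varepsilon_J(\nu)\Big)T_{\nu u}.
\]
This is zero by \eqref{eq: sign}.
\smallskip

\textbf{Case 2:} $Y_L\otimes_HY_K$.

This bimodule is generated by the elements $\omega_LT_u\otimes\omega_K$, where $u$ is shortest in $W_LuW_K$.
The image of such a generator is
\begin{equation}\label{eq: right boundary}
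\sum_{I=K\setminus\{s\}}[K:s]\sum_{x\in W_K\cap W^I}(-1)^{\ell(x)}\,f_{L,I}(T_{ux})\,T_{x'}.
\end{equation}
Since $ux\in W^I$, a term vanishes unless $ux\in N(L,I)$.

Suppose that this condition holds for some term.
Applying Lemma~\ref{lem: Coxeter}(2) to $u^{-1}$, we find $t\in K$ such that $u\in N(L,J^*)$, where $J^*:=K\setminus\{t^*\}$.
Set $J:=K\setminus\{t\}$ and $\nu:=w_Kw_J=w_{J^*}w_K$.
The condition now reads $x\in N(J^*,I)$.
By Lemma~\ref{lem: Coxeter}(3), it holds for exactly two terms:
\[
(I,x,x')=(J^*,1,\nu)\quad\text{and}\quad(I,x,x')=(J,\nu,1).
\]
Hence \eqref{eq: right boundary} equals
\[
\varepsilon_{J^*}(u)\Big([K:t^*]+[K:t](-1)^{\ell(\nu)}\varepsilon_J(\nu)\Big)T_{u\nu},
\]
which is again zero by \eqref{eq: sign}.
\end{proof}

\begin{definition}\label{def: classes}
For $1\le j\le r$, we define $p_j\in\HH^{2j}(H)$ to be the morphism
\[
H\xleftarrow{\ \simeq\ }Y\otimes_HY\xrightarrow{\ c_j\ }H[2j]
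\]
in the derived category of $H$-bimodules.
\end{definition}

By Proposition~\ref{prop: resolution}(1), the terms of $Y\otimes_HY$ are free over $R$, and their formation commutes with change of scalars.
The same formulas define $\partial$ and $c_j$ over every ring.
Thus, for any ring homomorphism $R\to R'$, the class $p_j$ of $H$ specializes to the class $p_j$ of $R'\otimes H$.

\begin{remark}
The following picture motivates the definition but is not used below.
For the group algebra of a finite group $W$, the complex $Y\otimes_HY$ comes from the product of two permutohedra in the complexified reflection representation.
The cocycle $c_j$ counts the intersections of a cell with those intersections of reflecting hyperplanes that have complex codimension $j$.
\end{remark}

\subsection{Restriction to finite parabolic subalgebras}
Let $I$ be spherical with $j:=|I|\ge1$.
We denote by $Y^I$, $Y^I_J$, $c^I_j$, and $p^I_j$ the objects constructed above for the Coxeter system $(W_I,I)$.

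\begin{proposition}\label{prop: top class}
\begin{enumerate}
\item In the derived category of $(H_I,H)$-bimodules, the morphism $p_j:H\to H[2j]$ equals $p^I_j\otimes_{H_I}H$.
\item In the derived category of $H_I$-bimodules, there is a distinguished triangle
\[
F_I\longrightarrow H_I\xrightarrow{\ p_j^I\ }H_I[2j]\longrightarrow F_I[1]
\]
in which $F_I$ is an iterated extension of the objects
\[
Y^I_J\big[|J|\big]\quad\text{and}\quad\tw{I}{(Y^I_J)}\big[j+|J|\big]\qquad(J\subsetneq I),
\]
each occurring once.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The inclusion $H_I\subseteq H$ induces a chain map $Y^I\otimes_{H_I}Y^I\to Y\otimes_HY$.
It is compatible with the augmentations, and $c_j$ restricts to $c_j^I$.
Extending it to a right $H$-linear map gives the assertion.

(2) The complex $U:=Y^I\otimes_{H_I}Y^I$ has top degree $2j$.
Since $N(I,I)\cap W_I=\{1\}$, the map $c_j^I:U_{2j}\to H_I$ is given by $\omega_Ih\otimes\omega_I\mapsto\sigma_I(h)$.
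This is an isomorphism, so we may take $F_I$ to be the subcomplex $U_{<2j}$.

The complex $U_{<2j}$ contains $Y^I_{<j}\otimes_{H_I}Y^I$, which is quasi-isomorphic to $Y^I_{<j}$ by Proposition~\ref{prop: resolution}.
The quotient is $Y^I_I[j]\otimes_{H_I}Y^I_{<j}\cong\tw{I}{(Y^I_{<j})}[j]$.
Filtering $Y^I_{<j}$ by degree completes the proof.
\end{proof}

\begin{example}
Let $S=\{s\}$, so that $H=R[T]/(T^2-aT-b)$.
Then $Y$ is the inclusion of the ideal generated by $1\otimes T-T\otimes1$ into $H\otimes H$, and $F_S$ is an extension of two shifts of $H\otimes H$.
Hence $p_1$ induces the familiar $2$-periodicity of the Hochschild cohomology of $H$.
\end{example}

\section{Finite generation and specialization functors}\label{sec: finite generation}

\subsection{The finite generation theorem}
From now on, $R$ is Noetherian.
Let $A$ be the polynomial ring over $R$ in $r$ variables of degrees $2,4,\ldots,2r$.
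It acts on cohomology through $p_1,\ldots,p_r$, as in Section~\ref{subsec: HH}.
The following theorem is the main result of this paper.
Its proof uses $p_j^I$ in the way that an Euler class is used in \cite{72QV}.

\begin{theorem}\label{thm: main}
Let $H$ be the Hecke algebra of a Coxeter group of finite rank over a commutative Noetherian ring $R$, with arbitrary parameters.
If $B$ is an $H$-bimodule that is finitely generated over $R$, then $\HH^*(H,B)$ is a finitely generated $A$-module.
\end{theorem}

\begin{proof}
For $I\subseteq S$ and an $(H_I,H)$-bimodule $B$, consider the $A$-module
\[
E_I(B):=\Ext^*_{H_I\otimes H^{\op}}(H,B).
\]
Let $J\subseteq I$ be spherical.
Since $H_I$ is free over $H_J$ and $\sigma_J$ is an involution, Frobenius reciprocity gives an $A$-module isomorphism
\begin{equation}\label{eq: reciprocity}
\Ext^*_{H_I\otimes H^{\op}}\big(H_I\otimes_{H_J}\tw{J}{H},\,B\big)\cong E_J(\tw{J}{B}).
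\end{equation}
Since $A$ is Noetherian, the complexes $C$ for which $\Ext^*_{H_I\otimes H^{\op}}(C,B)$ is finitely generated over $A$ are closed under shifts and extensions.
\smallskip

{\it Step 1.} We show that $E_I(B)$ is finitely generated over $A$ whenever $I$ is spherical and $B$ is finitely generated over $R$.

We use induction on $j=|I|$.
If $I=\emptyset$, then $E_I(B)=B$, concentrated in degree $0$.
Let $j\ge1$ and set $F:=F_I\otimes_{H_I}H$.
By Propositions~\ref{prop: resolution}(1) and~\ref{prop: top class}(2), $F$ is an iterated extension of shifts of the bimodules $H_I\otimes_{H_J}\tw{J}{H}$ with $J\subsetneq I$ and of their twists by $\sigma_I$.
By \eqref{eq: reciprocity}, the Ext modules from these bimodules to $B$ are
\[
E_J(\tw{J}{B})\quad\text{and}\quad E_J\big(\tw{J}{(\tw{I}{B})}\big).
\]
They are finitely generated by the induction hypothesis.
Hence so is $\Ext^*_{H_I\otimes H^{\op}}(F,B)$.

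By Proposition~\ref{prop: top class}, we have an exact sequence of $A$-modules
\[
E_I(B)\xrightarrow{\ p_j\ }E_I(B)\longrightarrow\Ext^*_{H_I\otimes H^{\op}}(F,B).
\]
Thus $E_I(B)/p_jE_I(B)$ is finitely generated.
Lift finitely many homogeneous generators to $E_I(B)$.
Since $p_j$ has positive degree and $E_I(B)$ vanishes in negative degrees, induction on the degree shows that these lifts generate $E_I(B)$.
\smallskip

{\it Step 2.} By Proposition~\ref{prop: resolution}, $H$ is an iterated extension of the finitely many objects $Y_J[|J|]$ with $J$ spherical.
By \eqref{eq: reciprocity} with $I=S$, we have $\Ext^*_{H\otimes H^{\op}}(Y_J,B)\cong E_J(\tw{J}{B})$.
The assertion now follows from {\it Step 1}.
\end{proof}

\begin{corollary}\label{cor: Fg}
\begin{enumerate}
\item Let $M$ and $N$ be $H$-modules that are finitely generated over $R$, with $M$ projective over $R$. Then $\Ext_H^*(M,N)$ is a finitely generated $A$-module.
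\item If $W$ is finite, then $\HH^*(H)$ is a finitely generated $R$-algebra. If $R$ is also a field, then $H$ satisfies \textbf{Fg}.
\item If $W$ is an affine Weyl group and $(a_s,b_s)=(q_s-1,q_s)$ with $q_s\in R$, then $\HH^*(H)$ is a finitely generated $R$-algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertion (1) follows from \eqref{eq: Ext and HH}.
For (2), take $B=H$ and use (1).

For (3), we use the theorem of Vign\'eras \cite{06Vig} that the affine Hecke algebra over the polynomial ring $\Z[q_s]$ is a finitely generated module over its center, which is a finitely generated algebra.
By specialization, $H$ is a finitely generated module over a finitely generated central $R$-subalgebra $Z$.
Regard $H$ as a bimodule over the Hecke algebra $Z\otimes H$ with ground ring $Z$.
Its Hochschild cochain complex is
\[
\Hom_Z(Z\otimes H^{\otimes\bullet},H)=\Hom_R(H^{\otimes\bullet},H).
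\]
Theorem~\ref{thm: main} over $Z$ shows that $\HH^*(H)$ is a finitely generated module over $Z[p_1,\ldots,p_r]$.
\end{proof}

\subsection{Support varieties}
Let $W$ be finite and let $R=k$ be an algebraically closed field.
For an $H$-module $M$, define the \emph{support variety} $V(M)\subseteq k^r$ to be the zero set of the annihilator of $\Ext_H^*(M,M)$ in $A$.

\begin{corollary}\label{cor: support}
Let $M$ and $N$ be nonzero $H$-modules.
\begin{enumerate}
\item The series $\sum_i\dim\Ext_H^i(M,N)\,z^i$ is a polynomial divided by $\prod_{j=1}^r(1-z^{2j})$.
\item We have $\dim V(M)=\cx(M)$. In particular, $M$ is projective if and only if $V(M)=\{0\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertion (1) follows from Corollary~\ref{cor: Fg}(1) and the Hilbert--Serre theorem.
For (2), the annihilator of $\Ext^*_H(M,M)$ kills the finitely generated module $\Ext^*_H(M,N)$.
Hence $\gamma(\Ext^*_H(M,N))\le\dim V(M)$, with equality for $N=M$.
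Finally, a module of complexity $0$ has finite projective dimension, so it is projective because $H$ is self-injective.
\end{proof}

By Corollary~\ref{cor: Fg}(2), the further results of \cite{04EHSST} on self-injective algebras satisfying \textbf{Fg} also apply to $H$.

We next compare different parameters.
Let $R=\C[v^{1/2}]$ and $H=H_{R;v}(\SG_n)$.
For $q\in\C$, the functor of \cite{26KLO} is given by $\calF_{\theta_q}(L)=L/(v^{1/2}-q)L$.

\begin{corollary}\label{cor: specialization}
Let $L$ be an $H$-module that is free of finite rank over $\C[v^{1/2}]$.
There is a closed subvariety of $\C\times\C^{n-1}$ whose fiber over every $q\in\C$, including $q=0$, is $V(\calF_{\theta_q}(L))$.
\end{corollary}

\begin{proof}
Take the support of the finitely generated $A$-module $E:=\Ext^*_H(L,L)$.
Set $\pi:=v^{1/2}-q$ and $\overline L:=L/\pi L$.
Since $L$ is free over $R$, we have $\Ext^*_H(L,\overline L)\cong\Ext^*_{H/\pi H}(\overline L,\overline L)$, and this isomorphism is $A$-linear because the $p_j$ commute with specialization.
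The sequence $0\to L\xrightarrow{\pi}L\to\overline L\to0$ shows that this module is an extension of a shift of $\{e\in E\mid\pi e=0\}$ by $E/\pi E$.
By Nakayama's lemma, $E/\pi E$ has support $\mathrm{Supp}(E)\cap\{\pi=0\}$.
This set also contains the support of $\{e\in E\mid\pi e=0\}$, and the assertion follows.
\end{proof}

\section{The complexity of $0$-Hecke algebra modules}\label{sec: complexity}

In this section, $R=k$ is any field and $n\ge3$.
We identify the simple reflections of $\SG_n$ with $[1,n-1]$.
The generators of $H_{k;0}(\SG_n)$ satisfy $T_i^2=-T_i$.
The irreducible modules are one-dimensional, and there is one for each assignment of a value $0$ or $-1$ to every $T_i$ \cite{79Norton}.
Recall that
\[
d_i(M)=\dim T_iM\quad\text{and}\quad\Delta(M)=\sum_{i=1}^{n-1}(-1)^{i-1}\binom{n-2}{i-1}d_i(M).
\]
In characteristic zero, $-d_i(M)$ is the character value $\chi_M(T_i)$.

\begin{theorem}\label{thm: complexity}
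Let $M$ and $N$ be $H_{k;0}(\SG_n)$-modules. Then $\cx(M)\le n-2$, and
\[
\lim_{z\to-1}\,(1+z)^{n-2}\sum_{i\ge0}\dim\Ext^i(M,N)\,z^i=\frac{\Delta(M)\Delta(N)}{2^{n-3}(n-1)!}.
\]
In particular, $\cx(M)=n-2$ whenever $\Delta(M)\neq0$.
\end{theorem}

\subsection{The proof of Theorem~\ref{thm: complexity}}
We use a version of the generalized Herbrand difference of \cite{11CD}.
Let $E$ be a graded vector space such that $P_E$ is rational and $\gamma(E)\le d$.
Set
\[
\eta_d(E):=\lim_{z\to-1}(1+z)^dP_E(z).
\]
Since $|P_E(z)|\le P_E(|z|)$, the limit exists, and it is zero if $\gamma(E)<d$.

Suppose that $E'$, $E$, and $E''$ are three such spaces in a long exact sequence
\[
\cdots\to(E'')^i\to E^i\to(E')^i\to(E'')^{i+1}\to\cdots.
\]
Then $P_E=P_{E'}+P_{E''}-(1+z)Q$, where $Q$ records the ranks of the connecting maps.
The coefficients of $Q$ are bounded by those of $P_{E'}$, so $(1+z)^{d+1}Q(z)\to0$ as $z\to-1^+$.
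Hence
\begin{equation}\label{eq: additivity}
\eta_d(E)=\eta_d(E')+\eta_d(E'').
\end{equation}

We write $\eta_d^I(M,N)$ for $\eta_d(\Ext^*_{H_I}(M,N))$.
All Ext modules below have rational series by Corollary~\ref{cor: Fg}(1).
The next lemma holds for any Coxeter group and any parameters.

\begin{lemma}\label{lem: recursion}
Let $I$ be spherical with $j=|I|\ge1$, and let $M$ and $N$ be $H_I$-modules.
Suppose that $\cx_J(M)\le d$ for all $J\subsetneq I$.
Then $\cx_I(M)\le d+1$, and
\[
2j\,\eta^I_{d+1}(M,N)=\sum_{J\subsetneq I}(-1)^{|J|}\Big(\eta_d^J(\tw{J}{M},N)+(-1)^j\,\eta_d^J(\tw{J}{M},\tw{I}{N})\Big).
\]
\end{lemma}

\begin{proof}
Set $E:=\Ext^*_{H_I}(M,N)$ and $G:=\Ext^*_{H_I}(F_I\otimes_{H_I}M,N)$.
The bimodule $Y_J^I$ is free on the right, and $Y_J^I\otimes_{H_I}M\cong H_I\otimes_{H_J}\tw{J}{M}$.
By Proposition~\ref{prop: top class}(2), Frobenius reciprocity, and \eqref{eq: additivity}, we have $\gamma(G)\le d$, and $\eta_d(G)$ is the right-hand side of the asserted equality.

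Let $K$ and $C$ be the kernel and cokernel of $p_j^I$ on $E$.
Then $(1-z^{2j})P_E=P_C-z^{2j}P_K$.
The triangle of Proposition~\ref{prop: top class}(2) gives $P_G=P_C+z^{2j-1}P_K$.
Hence $\gamma(K)\le d$, and
\[
(1-z^{2j})P_E(z)=P_G(z)-z^{2j-1}(1+z)P_K(z).
\]
For $0\le z<1$, the right-hand side is at most $P_G(z)$, so $\gamma(E)\le d+1$.
Multiplying by $(1+z)^d$ and letting $z\to-1^+$ gives $2j\,\eta_{d+1}(E)=\eta_d(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: complexity}]
For $J\subseteq[1,n-1]$, let $c(J)$ be the number of maximal intervals of $J$.
\smallskip

{\it Step 1.} We show by induction on $|I|$ that every $H_I$-module has complexity at most $|I|-c(I)$.

If $|I|\le1$, then $H_I$ is semisimple.
If $c(I)\ge2$, then every irreducible $H_I$-module is an outer tensor product of modules for the maximal intervals of $I$, and the bound follows from Section~\ref{subsec: complexity}.
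If $I$ is an interval of size $j\ge2$, then
\begin{equation}\label{eq: proper subsets}
|J|-c(J)\le j-2\quad\text{for all }J\subsetneq I,
\end{equation}
and the bound follows from Lemma~\ref{lem: recursion}.

Note that equality holds in \eqref{eq: proper subsets} only if $J$ is an interval of size $j-1$, or if $j=2$ and $J=\emptyset$.
\smallskip

{\it Step 2.} Set $\delta_i(M):=\dim M-2d_i(M)$.
For an interval $I=[a,b]$ of size $j$, set
\[
\delta_I(M):=\sum_{i=a}^b(-1)^{i-a}\binom{j-1}{i-a}\delta_i(M).
\]
We claim that for $j\ge2$ and all $H_I$-modules $M$ and $N$,
\begin{equation}\label{eq: eta formula}
\eta^I_{j-1}(M,N)=\frac{\delta_I(M)\,\delta_I(N)}{2^j\,j!}.
\end{equation}

Let $J_1:=[a,b-1]$ and $J_2:=[a+1,b]$, so that $\delta_I=\delta_{J_1}-\delta_{J_2}$.
Since $\sigma_I(T_i)=-1-T_{a+b-i}$, we have $\delta_i(\tw{I}{N})=-\delta_{a+b-i}(N)$.
The same rule holds for $J_1$ and $J_2$.
Thus, for $\{J,J'\}=\{J_1,J_2\}$,
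\begin{equation}\label{eq: delta twist}
\delta_J(\tw{J}{M})=(-1)^{j-1}\delta_J(M)\quad\text{and}\quad\delta_J(\tw{I}{N})=(-1)^{j-1}\delta_{J'}(N).
\end{equation}
Also, summing over the two choices of $(J,J')$, we have
\begin{equation}\label{eq: product}
\sum_{(J,J')}\delta_J(M)\big(\delta_J(N)-\delta_{J'}(N)\big)=\delta_I(M)\,\delta_I(N).
\end{equation}

Suppose first that $j=2$.
Since $H_{\{i\}}\cong k\times k$,
\begin{align*}
\eta_0^{\{i\}}(M,N)&=\tfrac12\big(\dim M\dim N+\delta_i(M)\delta_i(N)\big),\\
\eta_0^{\emptyset}(M,N)&=\dim M\dim N.
\end{align*}
Apply Lemma~\ref{lem: recursion} with $d=0$.
The multiples of $\dim M\dim N$ cancel.
By \eqref{eq: delta twist} and \eqref{eq: product}, the remaining terms give $4\eta_1^I(M,N)=\frac12\delta_I(M)\delta_I(N)$, which is \eqref{eq: eta formula}.

Now let $j\ge3$ and apply Lemma~\ref{lem: recursion} with $d=j-2$.
By {\it Step 1}, only $J_1$ and $J_2$ contribute.
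By the induction hypothesis and \eqref{eq: delta twist},
\[
2j\,\eta_{j-1}^I(M,N)=\frac{1}{2^{j-1}(j-1)!}\sum_{(J,J')}\delta_J(M)\big(\delta_J(N)-\delta_{J'}(N)\big).
\]
Together with \eqref{eq: product}, this proves \eqref{eq: eta formula}.
\smallskip

Finally, take $I=[1,n-1]$.
Since $n\ge3$, we have $\delta_I=-2\Delta$, and the stated formula follows.
If $\Delta(M)\neq0$, then $\eta^I_{n-2}(M,M)\neq0$, and hence $\cx(M)\ge n-2$.
\end{proof}

\subsection{Characters and complexity}

\begin{corollary}\label{cor: complexity}
\begin{enumerate}
\item The largest complexity of an $H_{k;0}(\SG_n)$-module is $n-2$. This is also the Krull dimension of $\HH^*(H_{k;0}(\SG_n))$.
\item If $\cx(M)\le d$, then $i\mapsto d_i(M)$ agrees on $[1,n-1]$ with a polynomial of degree at most $d$.
\item Let $F$ be an irreducible module on which the $T_i$ do not all act by the same scalar. Then $\cx(F)\ge p-1$ for every prime $p\le n-1$.
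\end{enumerate}
\end{corollary}

\begin{proof}
(1) The irreducible module on which $T_1$ acts by $-1$ and the other $T_i$ act by $0$ has $\Delta=1$.
This proves the first assertion.
The bimodule $H=H_{k;0}(\SG_n)$ has a filtration with quotients $\Hom_k(F,F')$, where $F$ and $F'$ are irreducible.
So $\gamma(\HH^*(H))\le n-2$ by \eqref{eq: Ext and HH}.
The opposite inequality holds because every $\Ext^*_H(M,N)$ is finitely generated over $\HH^*(H)$.

(2) Let $I$ be an interval of size $d+2$.
Then $H_I\cong H_{k;0}(\SG_{d+3})$ and $\cx_I(M)<d+1$.
By Theorem~\ref{thm: complexity}, the finite difference of order $d+1$ of $(d_i(M))_{i\in I}$ vanishes.
Since this holds for every such $I$, the assertion follows.

(3) Choose an interval $I$ of size $p$ on which $d_i(F)$ is not constant.
Since $(-1)^i\binom{p-1}{i}\equiv1\pmod p$, the invariant $\Delta$ of the restriction of $F$ to $H_I\cong H_{k;0}(\SG_{p+1})$ is congruent to $\sum_{i\in I}d_i(F)$ modulo $p$.
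This sum lies in $[1,p-1]$, so $\cx_I(F)=p-1$.
\end{proof}

\begin{remark}
(1) The values $1$, $2$, and at least $3$ of $n-2$ match the finite, tame, and wild representation types found for $n=3$, $n=4$, and $n\ge5$ in \cite{02DHT,11DY}.

(2) Bergh \cite{08Bergh} proved that if a non-semisimple self-injective algebra satisfies \textbf{Fg}, then its representation dimension exceeds the complexity of every module.
Hence the representation dimension of $H_{\C;0}(\SG_n)$ is at least $n-1$.

(3) For other finite Coxeter groups, Lemma~\ref{lem: recursion} bounds the complexity of $0$-Hecke modules by $|S|-1$.
We have not determined its largest value in those types.
\end{remark}

We close this section with the modules of \cite{26KLO}, so let $k=\C$.
For a standard Young tableau $Q$ of size $n$, the module $\mathscr D_Q$ has as a basis the set $\Gamma_Q$ of permutations with recording tableau $Q$.
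The generator $T_i$ sends $w\in\Gamma_Q$ to $-w$ if $\ell(s_iw)<\ell(w)$.
Otherwise, it sends $w$ to $s_iw$ if $s_iw\in\Gamma_Q$, and to $0$ if not.
Each $X_{\lambda/\mu}$ has a filtration whose successive quotients are modules $\mathscr D_Q$ \cite[Section 4.1]{26KLO}.

\begin{proposition}\label{prop: D and X}
The $H_{\C;0}(\SG_n)$-modules $\mathscr D_Q$ and $X_{\lambda/\mu}$ have complexity at most $n-3$.
\end{proposition}

\begin{proof}
By repeated use of Lemma~\ref{lem: recursion}, it is enough to show that $\mathscr D_Q$ is projective over $H_I$ whenever $|I|\le2$.
The algebra $H_I$ is then semisimple unless $I=\{s,t\}$ with $sts=tst$.
In that case, its projective indecomposable modules are the two one-dimensional modules on which $T_s=T_t$, and the two nonsplit extensions between the other two irreducible modules \cite{79Norton}.

The restriction of $\mathscr D_Q$ to $H_I$ is the direct sum of the spans of the sets $\Gamma_Q\cap W_Iu$, where $u$ is shortest in $W_Iu$.
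By the dual Knuth relations, each of the sets
\[
\{stsu\},\quad\{su,tsu\},\quad\{tu,stu\},\quad\{u\}
\]
is either contained in $\Gamma_Q$ or disjoint from it.
Adjoining those contained in $\Gamma_Q$ in the order listed gives a filtration whose successive quotients are among the four projective modules above.
\end{proof}

\begin{example}
In \cite[Theorems 4.16 and 4.19]{26KLO}, the Kazhdan--Lusztig cell module attached to $Q$ is given two $\C[v^{1/2}]$-forms.
At $v=0$, one becomes $\mathscr D_Q$, and the other becomes the semisimple module with the same composition factors.
Let $Q$ have shape $(n-1,1)$.
Then the irreducible module used in Corollary~\ref{cor: complexity}(1) is one of these factors.
So the semisimple specialization has complexity $n-2$, whereas $\cx(\mathscr D_Q)\le n-3$.
Thus support varieties distinguish two specializations that have the same character.
\end{example}

\section{Lifting of $0$-Hecke algebra modules}\label{sec: lifting}

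Let $m\ge1$, $\tau:=v^{1/m}$, $H:=H_{\C[\tau];v}(\SG_n)$, and $H_0:=H_{\C;0}(\SG_n)$.
We call an $H_0$-module \emph{$m$-liftable} if it is isomorphic to $L/\tau L$ for an $H$-module $L$ that is free of finite rank over $\C[\tau]$.
The setting of \cite{26KLO} is $m=2$.

The quasisymmetric characteristic $\ch$ identifies the Grothendieck group of $H_0$ with the group of integral quasisymmetric functions of degree $n$, and it takes induction products to products \cite{96DKLT}.
By \cite[Theorem 5.3]{26KLO}, $\ch([M])$ is symmetric if $M$ is $2$-liftable.
We prove a stable converse.
The first part below is an instance of the weak liftings of Auslander, Ding, and Solberg \cite{93ADS}.

\begin{theorem}\label{thm: lifting}
Let $M$ be an $H_0$-module.
\begin{enumerate}
\item If $m\ge2$, then $M$ is a direct summand of an $m$-liftable module of the same complexity.
\item If $m\ge3$, then $\ch([M])$ is symmetric if and only if there is an $m$-liftable module $M'$ such that $M\oplus M'$ is $m$-liftable.
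\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem: Rees}
Let $0=P_{-1}\subseteq P_0\subseteq\cdots\subseteq P_{m-1}=P$ be a filtration of a free $H_0$-module $P$.
Then $\bigoplus_{i=0}^{m-1}P_i/P_{i-1}$ is $m$-liftable.
\end{lemma}

\begin{proof}
Write $P=H_0^{\oplus l}$.
Since $v=\tau^m$, there is an algebra isomorphism $H/\tau^mH\cong H_0\otimes_\C\C[\tau]/(\tau^m)$.
Hence $\bigoplus_iP_i\,\tau^i$ is a submodule of $(H/\tau^mH)^{\oplus l}$.
Let $L$ be its preimage in $H^{\oplus l}$, which is free over $\C[\tau]$.
Since $P_{m-1}=P$, we have $\tau L\supseteq\tau^mH^{\oplus l}$.
Therefore $L/\tau L\cong\bigoplus_iP_i/P_{i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: lifting}]
Since $H_0$ is self-injective, every module embeds in a free module.

(1) Embed $M$ in a free module $P$.
Then $M\oplus P/M$ is $m$-liftable by Lemma~\ref{lem: Rees}, and $\cx(P/M)=\cx(M)$.

(2) We first check that every $m$-liftable module $L/\tau L$ has a symmetric characteristic.
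For a composition $\alpha$ of $n$, let $w_\alpha$ be the product, in increasing order, of the simple reflections of the Young subgroup $\SG_\alpha$.
By \cite[Theorem 5.4]{26KLO}, an $H_0$-module has a symmetric characteristic if and only if the trace of $T_{w_\alpha}$ is unchanged by rearranging the parts of $\alpha$.
If $\beta$ is a rearrangement of $\alpha$, then a permutation $d$ that rearranges the blocks and is increasing on each of them satisfies $T_dT_{w_\alpha}=T_{w_\beta}T_d$.
Since $T_d$ is invertible over $\C(\tau)$, the two traces agree on $L$, and hence on $L/\tau L$.
This proves the ``if'' part.

For the converse, let $G$ be the free abelian group on the isomorphism classes of indecomposable $H_0$-modules.
Let $G'$ be the subgroup generated by the classes of $m$-liftable modules.
Given modules $N'\subseteq N$, embed $N$ in a free module $P$.
Since $m\ge3$, Lemma~\ref{lem: Rees} shows that both
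\[
N\oplus P/N\quad\text{and}\quad N'\oplus N/N'\oplus P/N
\]
are $m$-liftable.
Thus $N$ and $N'\oplus N/N'$ have the same image in $G/G'$.
It follows that the map $G\to G/G'$ factors through $\ch$.

For a partition $\lambda$ of $n$, induce the character $T_i\mapsto-1$ from the parabolic subalgebra of type $\lambda$ to $H$.
Its specialization is $m$-liftable, and its characteristic is the complete homogeneous symmetric function $h_\lambda$.
The $h_\lambda$ form a $\Z$-basis of the symmetric functions of degree $n$.
Hence, if $\ch([M])$ is symmetric, the class of $M$ lies in $G'$.
Since $m$-liftable modules are closed under direct sums, this class is a difference of the classes of two $m$-liftable modules $M''$ and $M'$.
By the Krull--Schmidt theorem, $M\oplus M'\cong M''$.
\end{proof}

\end{document}
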